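\documentclass{amsart}
\usepackage{amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\M}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\Erg}{\operatorname{Erg}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\SL}{\mathrm{SL}}

\title[Borel complexity of orbit equivalence for countable groups]{Invariant measures and Borel complexity of orbit equivalence for countable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for every countably infinite group $\Gamma$, the universal $S_\infty$-relation Borel reduces to orbit equivalence of free minimal subshifts of $\{0,1\}^\Gamma$, and of Toeplitz subshifts when $\Gamma$ is residually finite. For free minimal Cantor actions, a single reduction works for all equivalence relations between conjugacy and orbit equivalence. The matching upper bound, which holds for $\Z^d$, is false in general: we give a group for which orbit equivalence is not analytic.
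\end{abstract}
\maketitle

\section{Introduction}

This paper is about the difficulty of classifying minimal actions of a countable group on the Cantor space. Its starting point is a theorem of Melleray on actions of $\Z$.

Two actions of a group $\Gamma$ on Cantor spaces $X,X'$ are \emph{conjugate} if there is an equivariant homeomorphism $X\to X'$. They are \emph{orbit equivalent} if some homeomorphism $X \to X'$ maps orbits onto orbits. Such a homeomorphism carries the simplex $\M(X)$ of invariant probability measures onto $\M(X')$, so these simplices are then affinely homeomorphic.

An equivalence relation $R$ \emph{Borel reduces} to $R'$ if $R$ is the inverse image of $R'$ under a Borel map between the underlying standard Borel spaces. We write $E_{S_\infty}$ for the universal orbit equivalence relation of Borel actions of $S_\infty$. Camerlo and Gao \cite{CG} proved that homeomorphism of nonempty closed subsets of the Cantor space is Borel bireducible with $E_{S_\infty}$. This was used to obtain the following.

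\begin{theorem*}[Melleray \cite{M}]
Orbit equivalence of Toeplitz subshifts of $\{0,1\}^\Z$ is Borel bireducible with $E_{S_\infty}$.
\end{theorem*}

Gao, Li and Sun \cite{GLS} have since studied smaller classes of minimal homeomorphisms. Conjugacy and flip conjugacy were shown to be complete analytic in \cite{DK}, and the degree of conjugacy was found recently.

\begin{theorem*}[Dai--Deng--Shi--Wu--Yang \cite{D1}]
Conjugacy of minimal homeomorphisms of the Cantor space is Borel bireducible with $E_{S_\infty}$.
\end{theorem*}

These two reductions are unrelated, and both are specific to $\Z$. In particular, Melleray obtains his orbit equivalences from the theorem of Giordano, Putnam and Skau \cite{GPS}: two minimal homeomorphisms are orbit equivalent as soon as a homeomorphism matches their invariant measures. This theorem extends to $\Z^d$ \cite{GMPS}, but it is not known for amenable groups in general (see \cite{GL} for recent progress). We prove a common strengthening of the two results, with no assumption on the group.

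\begin{theorem}\label{t:A}
Let $\Gamma$ be a countably infinite group. There is a Borel map $A\mapsto X_A$, from nonempty closed subsets of the Cantor space to free minimal actions of $\Gamma$ on the Cantor space, such that the following conditions are equivalent.
\begin{enumerate}
\item $A$ and $A'$ are homeomorphic.
\item $X_A$ and $X_{A'}$ are conjugate.
\item $X_A$ and $X_{A'}$ are orbit equivalent.
\item $\M(X_A)$ and $\M(X_{A'})$ are affinely homeomorphic.
\end{enumerate}
\end{theorem}

So $E_{S_\infty}$ reduces to every equivalence relation lying between (2) and (4). For instance, conjugacy and continuous orbit equivalence are Borel bireducible with $E_{S_\infty}$ for every $\Gamma$, and so is flip conjugacy for $\Z$ (Corollary \ref{c:exact}).

The $X_A$ cannot all be subshifts, because conjugacy of subshifts is a countable Borel equivalence relation. Once condition (2) is dropped, they can.

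\begin{theorem}\label{t:B}
Let $\Gamma$ be a countably infinite group. There is a Borel map $A\mapsto S_A$, with values in the free minimal subshifts of $\{0,1\}^\Gamma$, such that the following conditions are equivalent.
\begin{enumerate}
\item $A$ and $A'$ are homeomorphic.
\item $S_A$ and $S_{A'}$ are orbit equivalent.
\item $\M(S_A)$ and $\M(S_{A'})$ are affinely homeomorphic.
\end{enumerate}
If $\Gamma$ is residually finite, every $S_A$ can be taken to be a Toeplitz subshift.
\end{theorem}

It remains to ask whether orbit equivalence is \emph{exactly} as complex as $E_{S_\infty}$ for every group, as it is for $\Z^d$. The answer is no. Here $\F_5$ is the free group of rank $5$.

\begin{theorem}\label{t:C}
There is a semidirect product $\Gamma=\Z^2\rtimes\F_5$ for which orbit equivalence of free minimal Cantor actions is not analytic. In particular it is strictly more complex than $E_{S_\infty}$, and it does not Borel reduce to the orbit equivalence relation of any Borel action of a Polish group.
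\end{theorem}

Several ideas below come from earlier work. We create invariant measures by filling holes of positive measure with a variable symbol, as Williams \cite{Wi} did for Toeplitz sequences. To get conjugacies, we let a product of finite symmetric groups permute the labels of an almost one-to-one extension. This device is due to Dai, Deng, Shi, Wu and Yang \cite{D2}, who used it for $\Z$-actions on general compact spaces. Coding a compact set by isolated points accumulating on it is taken from \cite{Zi,D2}. Sparse modifications of a free action are in the spirit of \cite{We,E}, our marker arguments follow \cite{GJS}, and our nested tiles are a form of the toasts of \cite{GJKS}. The separability argument of the last section is that of \cite{P,H,GP}. The two main additions are a way to control all invariant measures without F\o lner sets, and a direct construction of orbit equivalences that replaces \cite{GPS}.

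After some background, we build in Section \ref{s:tiles} a family of labelled extensions and compute their ergodic measures. Section \ref{s:rearr} constructs orbit equivalences between such extensions and turns them into subshifts. Theorems \ref{t:A} and \ref{t:B} are proved in Section \ref{s:red}, and Theorem \ref{t:C} in Section \ref{s:nonan}.

\section{Background}

\subsection{Notations and first definitions}
Fix a countably infinite group $\Gamma$ with identity $e$. A \emph{$\Gamma$-space} is a nonempty, compact, metrizable, zero-dimensional space on which $\Gamma$ acts by homeomorphisms. We write $\Erg(X)\subseteq\M(X)$ for the space of ergodic measures. The shift on $\Sigma^\Gamma$ is given by $(\gamma a)(\delta)=a(\delta\gamma)$, and we refer to the elements of $\Gamma$ as \emph{sites}.

A configuration $a$ is \emph{Toeplitz} if for each $\gamma$ there is a finite index subgroup $\Lambda$ such that $a$ is constant on $\gamma\Lambda$. Its orbit closure is then a \emph{Toeplitz subshift}. These are exactly the minimal subshifts which are almost one-to-one extensions of $\Gamma$-odometers \cite{CP}.

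Spaces of closed sets carry the Effros Borel structure \cite{K}. A Cantor subset of a zero-dimensional compact space can be identified with $2^\omega$ in a Borel way. Thus a Borel family of free minimal subsets of a fixed $\Gamma$-space yields a Borel family of actions on $2^\omega$.

In a free $\Gamma$-space, small clopen neighborhoods of a point have many disjoint translates. Their measures are therefore small, uniformly over all invariant measures. If a graph on a clopen set is given by finitely many group elements and has degree at most $d$, the greedy algorithm gives a clopen maximal independent set and a continuous proper coloring with $d+1$ colors. A \emph{finite clopen relation} is an equivalence relation $R$, contained in the orbit relation, such that $\{\gamma\colon \gamma y\mathrel R y\}$ is finite and locally constant in $y$.

\begin{theorem}[Elek \cite{E}]\label{t:elek}
There is a free minimal $\Gamma$-space with an invariant probability measure.
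\end{theorem}

\subsection{The extension defined by a function}
Let $W$ be a $\Gamma$-space, $\Sigma$ a compact metrizable zero-dimensional space and $f\colon W\to\Sigma$ a Borel map. Put
$$\iota_f(w)=\big(w,(f(\gamma w))_{\gamma\in\Gamma}\big),\qquad W[f]=\overline{\iota_f(W)}\subseteq W\times\Sigma^\Gamma .$$
Then $W[f]$ is the Stone space of the $\Gamma$-invariant algebra of subsets of $W$ generated by the clopen sets and the sets $f^{-1}(B)$, for $B\subseteq \Sigma$ clopen. This gives the following facts.

\begin{lemma}\label{l:stone}
\begin{enumerate}
\item If $f^{-1}(B)\triangle f'^{-1}(B)$ is clopen for every clopen $B$, then $\iota_f(w)\mapsto\iota_{f'}(w)$ extends to a conjugacy from $W[f]$ to $W[f']$.
\item If $W$ is minimal and each nonempty set of the above algebra has nonempty interior, then $W[f]$ is minimal.
\end{enumerate}
\end{lemma}

\subsection{Two auxiliary actions}
The first will be the base of our subshifts. It has room for two extra bits at each visit to a clopen set.

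\begin{prop}\label{p:base}
There exist a free minimal subshift $Y\subseteq\{0,1\}^\Gamma$ with an invariant measure, a nonempty clopen $G\subseteq Y$, and $c_1,c_2\in\Gamma$ with $c_1G\cap c_2G=\emptyset$, having the following property. Each $y\in Y$ can be recovered from any configuration which agrees with $y$ at all sites $\gamma$ such that $\gamma y\notin c_1G\cup c_2G$. If $\Gamma$ is residually finite, $Y$ can be taken to be Toeplitz.
\end{prop}

\begin{proof}
Let $Y_0$ be given by Theorem \ref{t:elek}; in the residually finite case, take a free odometer. We define $f\colon Y_0\to\{0,1\}$ in stages. Call $A\subseteq Y_0$ \emph{readable} if there is a clopen $\tilde A\subseteq\{0,1\}^\Gamma$ such that, however $f$ is completed, $y\in A$ if and only if the itinerary $(f(\gamma y))_\gamma$ is in $\tilde A$. At the start of each stage, $f$ is defined and continuous outside a nonempty readable clopen set $N$. Initially $N=Y_0$.

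Each stage begins as follows. Fix $q\in N$. In the infinite set $\{\gamma\colon\gamma q\in N\}$, choose a three-element set $C=\{e,c_1,c_2\}$. Then choose there a six-element set $D$, disjoint from $C$, with $|D\eta\cap D|\le2$ for all $\eta\ne e$. For this it is enough to pick each new element outside $D_0D_0^{-1}D_0$, where $D_0$ is the set of elements already picked.

Let $N'$ be a clopen neighborhood of $q$ with $(C\cup D)N'\subseteq N$, which is disjoint from its translates by the nontrivial elements of $(C\cup D)^{-1}DD^{-1}(C\cup D)$. Set $f=1$ on $DN'$ and $f=0$ on $N\setminus(C\cup D)N'$. Then, whatever the values of $f$ on $CN'$,
$$y\in N'\iff \forall d\in D\ \ \big(dy\in N\text{ and }f(dy)=1\big).$$
Indeed, the right-hand side gives $dy\in\gamma_dN'$ with $\gamma_d\in C\cup D$. By the choice of $N'$, the element $\eta=d^{-1}\gamma_d$ does not depend on $d$. Then $D\eta\subseteq C\cup D$, which forces $\eta=e$. So $N'$ is readable. We shall now define $f$ on $c_1N'\cup c_2N'$, and start the next stage with $N'$ in place of $N$.

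At the first stage we set $f=0$ on $c_1N'\cup c_2N'$. The elements $c_1,c_2$ of this stage are those of the statement.

Each later stage takes care of one element $\gamma_0\ne e$. Choose a finite $E_0$ with $E_0N'=Y_0$ and a large finite $E\subseteq\Gamma$, and put $H=E_0^{-1}E$. Every set $Hy$ has at least $|E|/|E_0|$ points in $N'$. Let $V\subseteq N'$ be a clopen set, maximal among those for which the sets $Hv$, $v\in V$, are pairwise disjoint. Then $Y_0=LV$, where $L=E_0H^{-1}H$ has at most $|E_0|^3|E|^2$ elements. Color $V$ continuously with $2|L|+1$ colors, so that $v$ and $\lambda^{-1}\gamma_0\lambda v$ have different colors whenever $\lambda\in L$ and both points are in $V$.

Put $f(c_1y)=1_V(y)$ for $y\in N'$. Write the color of $v\in V$ in binary on the points $c_2y$, for $y\in Hv\cap N'$, following a fixed ordering of $H$. There is enough room when $E$ is large. Put $f=0$ on the rest of $c_2N'$. Each color class $V_i$ is now readable. So every itinerary $a$ satisfies the closed condition
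$$\exists \lambda\in L\ \exists i\quad \lambda^{-1}a\in\tilde V_i\ \text{ and }\ \lambda^{-1}\gamma_0a\notin\tilde V_i,$$
which implies $\gamma_0a\ne a$.

We may arrange that the sets $N$ decrease to a point $p$. Let $Y$ be the closure of the set of itineraries of points outside $\Gamma p$. It is free by construction. Since $f$ is continuous off $p$, it is minimal, and it is Toeplitz if $Y_0$ is an odometer. It has an invariant measure because $\Gamma p$ is null. Finally, let $G=Y\cap\tilde N'$, for the set $N'$ of the first stage. The rule defining $\tilde N'$ is insensitive to the permitted changes. It therefore locates the sites where changes may have occurred, and $y$ has the letter $0$ at those sites.
\end{proof}

The second action provides symmetries. For $\Gamma=\Z$, compare \cite[Theorem 4.2]{D2}.

\begin{prop}\label{p:K}
Let $K$ be a metrizable profinite group. There exist a minimal $\Gamma$-space $Z$, a continuous action of $K$ on $Z$ commuting with $\Gamma$, and a continuous $K$-equivariant map $\kappa\colon Z\to K$, with the following properties. The $\Gamma$-space $Y=Z/K$ is free, and it carries an ergodic measure $\nu$ which has exactly one invariant lift $\hat\nu$ to $Z$.
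\end{prop}

\begin{proof}
Take $Y_0$ as in Theorem \ref{t:elek}, with an ergodic measure $\nu_0$. On $Y_0\times K^\Gamma$, let $\Gamma$ act diagonally and let $K$ act by left multiplication on $K^\Gamma$. The product $m$ of $\nu_0$ and Haar measure is $K$-invariant, $\Gamma$-ergodic and of full support.

Given a finite clopen relation $R$ on $Y_0$ and a locally constant $\xi\colon Y_0\to K$, let $Z(R,\xi)$ be the set of all $(y,u)$ such that $u(\gamma)\xi(\gamma y)^{-1}$ depends only on the $R$-class of $\gamma y$. Order $Y_0\cong2^\omega$ lexicographically, and let $\rho(y)y$ be the least point in the class of $y$. The continuous map
$$p_{R,\xi}(y,u)=\Big(y,\big(u(\rho(\gamma y)\gamma)\,\xi(\gamma y)\big)_\gamma\Big)$$
commutes with $\Gamma$ and $K$, and its image is $Z(R,\xi)$. Hence $Z(R,\xi)$ has a dense orbit.

Fix clopen partitions $\mathcal A_n$ of $Y_0\times K^\Gamma$, with mesh tending to $0$, whose atoms are permuted by $K$. We define $Z_n=Z(R_n,\xi_n)$ by induction, starting from equality and a constant $\xi_0$. Let $(y,u)$ have a dense orbit in $Z_n$. There are a finite $T\subseteq\Gamma$ and a clopen $V\ni y$ with the following property: if $y'\in V$ and $u'|_T=u|_T$, then the orbit of $(y',u')$ meets every atom of $\mathcal A_n$ that meets $Z_n$.

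Enlarge $T$ so that $Ty$ is $R_n$-saturated. Shrink $V$ so that the sets $\gamma V$, $\gamma\in T$, are disjoint, $R_n$ and $\xi_n$ look the same on all the sets $Ty'$, $y'\in V$, and $\nu_0(TV)<2^{-n}$. Define $R_{n+1}$ by making each $Ty'$ a single class, and put $\xi_{n+1}=u(\gamma)$ on $\gamma V$ for $\gamma\in T$. Nothing is changed outside $TV$.

Then $Z_{n+1}\subseteq Z_n$. Every point of $Z_{n+1}$ has a translate $(y',u')$ with $y'\in V$ and $u'|_T=ku|_T$ for some $k\in K$. So its orbit meets all atoms of $\mathcal A_n$ that meet $Z_n$. It follows that $Z=\bigcap_n Z_n$ is minimal. Put $\kappa(y,u)=u(e)$. The quotient $Z/K$ is free since it factors onto $Y_0$.

By the Borel--Cantelli lemma, the maps $p_{R_n,\xi_n}$ converge $m$-almost everywhere. The image $\hat\nu$ of $m$ under their limit is an ergodic $K$-invariant measure on $Z$. If an invariant measure $\lambda$ has the same image $\nu$ on $Z/K$, then $\int k_*\lambda\,dk=\hat\nu$. Since $\hat\nu$ is extreme, $\lambda=\hat\nu$.
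\end{proof}

\section{Labelled extensions and their invariant measures}\label{s:tiles}

We are going to write labels from a compact space $C$ inside larger and larger sparse tiles. The density of the labels decreases slowly to zero near the boundary of a tile. As a result, a limit of large tiles sees a single label, with a single intensity $t\in[0,1]$, and no boundary. This is what replaces the F\o lner condition.

\subsection{A sequence of sparse tilings}
Fix a free minimal $\Gamma$-space $Y$, a measure $\nu\in\Erg(Y)$, a nonempty clopen $G\subseteq Y$, and integers $k_n\ge2$ for $n\ge1$. We also fix the following objects.
\begin{itemize}
\item Finite symmetric sets $e\in\Omega_1\subseteq\Omega_2\subseteq\cdots$ with union $\Gamma$.
\item A continuous injection $\theta\colon Y\to(0,1)\setminus\Q$.
\item Rationals $t_n\in[0,1]$, such that each rational of $[0,1]$ equals $t_n$ for infinitely many odd $n$.
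\item A compact $F\subseteq G$ with $\eta=\nu(F)>0$, which is null for every other ergodic measure. It exists by the ergodic decomposition theorem and inner regularity.
\item Clopen sets $G\supseteq F_1\supseteq F_2\supseteq\cdots$ with intersection $F$, such that $\nu(\Omega_n^n(F_n\setminus F))<2^{-n-1}\eta$.
\end{itemize}
For a clopen $O\subseteq Y$, put
$$\delta_n(y,O)=\tfrac1n\min\big(\{n\}\cup\{j\ge0\colon y\in\Omega_n^jO\}\big).$$
This locally constant function is $0$ on $O$ and $1$ outside $\Omega_n^nO$. It changes by at most $1/n$ when $y$ is moved by an element of $\Omega_n$.

Stage $n$ of the construction starts from a finite clopen relation $R_{n-1}$, a locally constant function $g_n\colon Y\to[0,1]\cap\Q$ and a finite symmetric set $B_n\supseteq\Omega_n$. Initially $R_0$ is equality, $g_1=1_{F_1}$ and $B_1=\Omega_1$.

\emph{Shapes.} Choose a clopen partition $\cP_n$ of mesh less than $1/n$, on whose atoms $g_n$ is constant. We require it to be compatible with the sets $\{\theta<g_n\}$ and $\{\theta<t_n-j/n\}$, $0\le j\le n$. We also require it to be compatible with the sets $U_m$ and $\gamma V_{Q,i}$, $\gamma\in\hat T(Q)$, defined at the earlier stages.

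For $y\in Y$, define $T(y)\subseteq\Gamma$ by letting $T(y)y$ be the $R_{n-1}$-saturation of $B_n\Omega_n^ny$, and put $\hat T(y)=B_n^2T(y)$. Let $\mathcal Q_n$ be a clopen partition such that, as $y$ ranges over an atom $Q$, the set $T(y)=T(Q)$ is constant, and so is the $\cP_n$-atom of $\gamma y$ for each $\gamma\in\hat T(Q)$.

\emph{Markers.} Choose points $y_Q\in Q$ in distinct orbits. For each $Q$ choose $\gamma_{Q,1},\dots,\gamma_{Q,k_n}$ such that $\gamma_{Q,i}y_Q\in Q$ and the sets $\hat T(Q)\gamma_{Q,i}$ are pairwise disjoint. For small clopen neighborhoods $V_Q$ of the $y_Q$, put
$$V_{Q,i}=\gamma_{Q,i}V_Q\subseteq Q,\qquad V_{n,i}=\bigcup_{Q\in\mathcal Q_n}V_{Q,i},\qquad V_n=\bigcup_iV_{n,i}.$$
A point $v\in V_{n,i}$ is a \emph{marker} of level $n$ in \emph{slot} $i$. Its \emph{tile} is $T(v)v$ and its \emph{enlarged tile} is $\hat T(v)v$. For $y\in V_Q$, the $k_n$ markers $\gamma_{Q,i}y$ form a \emph{pack}. Let $\hat T_n$ be the union of the enlarged tiles of level $n$. We take the $V_Q$ so small that:
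\begin{itemize}
\item the enlarged tiles are pairwise disjoint;
\item the $R_{n-1}$-saturations of the unions of enlarged tiles of distinct packs are disjoint;
\item $\lambda(\Omega_n^n\hat T_n)<2^{-n-1}\eta$ for all $\lambda\in\M(Y)$.
\end{itemize}
Define $R_n\supseteq R_{n-1}$ by making each of these saturations a single class.

\emph{Active sets.} Put $\tau_n=\max(0,t_n-\delta_n(\cdot,V_n))$, and define the clopen set
$$U_n=\{\theta<\min(g_n,\tau_n)\}\ \text{ for odd } n,\qquad U_n=V_n\cap\{g_n=1\}\ \text{ for even } n.$$
Next put
$$O_n=(F_n\setminus F_{n+1})\cup\hat T_n,\qquad g_{n+1}=\min(g_n,\delta_n(\cdot,O_n)).$$
Since $\nu(\Omega_m^mO_m)<2^{-m}\eta$ for all $m$, the set $\{g_n=1\}$ is nonempty. Thus $U_n\cap V_{n,1}\neq\emptyset$ for even $n$. Choose a finite symmetric set $E_n$ containing all the $\gamma_{Q,i}\gamma_{Q,j}^{-1}$ and such that, if $n$ is even, $E_n(U_n\cap V_{n,1})=Y$. Finally let $B_{n+1}=B_n\cup\Omega_{n+1}\cup E_n^2$. This ends stage $n$.

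Put $g=\inf_n g_n$. The construction has the following properties.
\begin{itemize}
\item[(T1)] Tiles of level $n$ are $R_{n-1}$-saturated, and the enlarged tiles of a pack of level $n$ lie in a single $R_n$-class.
\item[(T2)] $U_n\subseteq G\cap\Omega_n^nV_n$, and $U_n$ misses $\hat T_m$ for $m<n$. Hence, if $u\in U_m$ and $u'\in U_{m'}\cap B_nu$ with $m,m'\ge n$, then $m=m'$ and $u,u'$ are in the same tile of level $m$.
\item[(T3)] Let $v,v'$ be in the same pack of level $n$, and let $\gamma\in\hat T(v)$. Then $\gamma v$ and $\gamma v'$ are in the same atom of $\cP_n$. They belong to the same sets $U_m$, $m\ge1$.
\item[(T4)] $\{g>0\}\subseteq F\setminus\bigcup_n U_n$, and $\nu(\{g=1\})>0$. Moreover $g$ is rational $\nu$-almost everywhere, and $\lambda(U_n)<2^{-n}$ for all $\lambda\in\M(Y)$.
\end{itemize}
In (T3), the case $m\le n$ follows from the choice of $\cP_n$ and the equality $\tau_n(\gamma v)=\tau_n(\gamma v')$, while the case $m>n$ follows from (T2). The rationality of $g$ comes from the Borel--Cantelli lemma.

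We pull all these objects back to any extension $W$ of $Y$, without changing their names. Suppose that $\Sigma$ has a distinguished isolated point $*$. A \emph{decoration} of $W$ is a map $f\colon W\to\Sigma$ which is continuous on each $U_n$ and equals $*$ outside $\bigcup_n U_n$. By (T2), a decoration is continuous on the union of the tiles of any given level.

\subsection{Labels}
We work in one of two settings.
\begin{itemize}
\item[(a)] $Z=Y$ and $\hat\nu=\nu$. For $v\in V_n$, $s_n(v)$ is the slot of $v$.
\item[(b)] $Z,Y,\nu,\hat\nu$ are given by Proposition \ref{p:K} for $K=\prod_n\Sym(k_n)$, and $G=Y$. For $v\in V_n\subseteq Z$ we put $s_n(v)=\kappa(v)_n(1)$.
\end{itemize}
In both settings the following holds.
\begin{itemize}
\item[(T5)] Given $z\in Z$ and integers $1\le i_n\le k_n$, there are $z_n\in V_n$ such that $z_n\to z$, $s_n(z_n)=i_n$, and $\gamma z_n,\gamma z$ are in the same atom of $\cP_n$ for all $\gamma\in\Omega_n$.
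\end{itemize}
In setting (a), this is because each $V_{n,i}$ meets each atom of $\mathcal Q_n$. In setting (b), first lift such points using the openness of $Z\to Y$. Then correct $s_n(z_n)$ by an element of the $n$-th factor of $K$; these elements tend to the identity.

\begin{lemma}\label{l:min}
For every decoration $f$ of $Z$, the space $Z[f]$ is free and minimal.
\end{lemma}

\begin{proof}
Given $z$, take the points $z_n$ of (T5) along odd $n$ with $t_n=0$, so that $U_n=\emptyset$. Fix $\gamma$. For large $n$, the point $\gamma z_n$ is in a tile of level $n$. So $f$ is continuous at $\gamma z_n$, and $\gamma z_n\notin U_m$ for $m\ge n$. For $m<n$, it is in $U_m$ exactly when $\gamma z$ is. Hence $f(\gamma z_n)\to f(\gamma z)$, and Lemma \ref{l:stone}(2) applies. Freeness is inherited from $Y$.
\end{proof}

Let $C$ be a nonempty compact metrizable zero-dimensional space. A \emph{labelling} by $C$ is a sequence $\ell$ of maps $\ell_n\colon\{1,\dots,k_n\}\to C$, for $n$ odd, whose ranges converge to $C$ in the Hausdorff metric. Let $U$ be the union of the $U_n$ for odd $n$. We define a decoration $f_\ell\colon Z\to C\sqcup\{*\}$ as follows. If $n$ is odd and $u\in U_n$ is in the tile of $v\in V_n$, then $f_\ell(u)=\ell_n(s_n(v))$. Outside $U$ we put $f_\ell=*$.

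For $t\in[0,1]$ and $c\in C$, say that a pair $(z,a)$ has \emph{type} $(t,c)$ if the following holds for every $\gamma$. If $\gamma z\in U$, then $a(\gamma)=f_\ell(\gamma z)$. Otherwise $a(\gamma)\in\{c,*\}$, and
$$a(\gamma)=\begin{cases}c&\text{if }\theta(\gamma z)<\min(t,g(\gamma z)),\\ *&\text{if }\theta(\gamma z)>\min(t,g(\gamma z)).\end{cases}$$

\begin{lemma}\label{l:type}
Every point of $Z[f_\ell]$ has a type. For all $z,t,c$, some point of $Z[f_\ell]$ above $z$ has type $(t,c)$.
\end{lemma}

\begin{proof}
Write $\iota=\iota_{f_\ell}$ and $\varphi_n=\min(g_n,\tau_n)$. Let $(z,a)=\lim_j\iota(z_j)$. By continuity, $a(\gamma)=f_\ell(\gamma z)$ whenever $\gamma z\in U$. The point $\iota(z)$ has type $(0,c)$ for any $c$. So, after a translation, we may assume that $z\notin U$ and $a(e)=c\in C$. Then $z_j\in U_{n_j}$, with $n_j$ odd and tending to infinity.

Suppose that $\gamma z\notin U$. By (T2), for large $j$ the value $f_\ell(\gamma z_j)$ equals $f_\ell(z_j)$ if $\theta(\gamma z_j)<\varphi_{n_j}(\gamma z_j)$, and equals $*$ otherwise. Passing to a subsequence, assume that $\varphi_{n_j}(\gamma z_j)$ has a limit $\varphi(\gamma)$ for every $\gamma$. It is enough to show that
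$$\varphi(\gamma)=\min(t,g(\gamma z)),\qquad\text{where }t=\sup\varphi .$$

For $N\le n$ we can write $\varphi_n=\min(g_N,\psi_{N,n})$, where
$$\psi_{N,n}=\min\big(\{\tau_n\}\cup\{\delta_m(\cdot,O_m)\colon N\le m<n\}\big).$$
The function $\psi_{N,n}$ changes by at most $1/N$ under $\Omega_N$. Since each $g_N$ is continuous, $\varphi(\gamma)\le g(\gamma z)$. Suppose that this inequality is strict. Then for each $N$ we have $\varphi_{n_j}(\gamma z_j)=\psi_{N,n_j}(\gamma z_j)$ for large $j$. Hence $\varphi(\gamma')\le\varphi(\gamma)+1/N$ for all $\gamma'\in\Omega_N\gamma$. Letting $N\to\infty$ gives $\varphi(\gamma)=t$, as required.

Conversely, choose odd $n_j\to\infty$ and integers $i_{n_j}$ with $t_{n_j}\to t$ and $\ell_{n_j}(i_{n_j})\to c$, and apply (T5). For each $\gamma$ we have $\varphi_{n_j}(\gamma z_{n_j})\to\min(t,g(\gamma z))$. If $\gamma z\notin U$, then for large $j$ the point $\gamma z_{n_j}$ is in no $U_m$ with $m\neq n_j$ odd. So any cluster point of $(\iota(z_{n_j}))_j$ has type $(t,c)$.
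\end{proof}

Let $Z_t=\{z\colon\theta(z)<\min(t,g(z))\}$. Let $f_{t,c}$ be equal to $c$ on $Z_t$ and to $f_\ell$ elsewhere. By (T4) and the choice of $\theta$, the set $\{\theta=\min(t,g)\}$ is $\hat\nu$-null. So Lemma \ref{l:type} shows that
$$\nu_{t,c}=(\iota_{f_{t,c}})_*\hat\nu$$
is an ergodic measure on $Z[f_\ell]$.

\begin{prop}\label{p:erg}
The ergodic measures of $Z[f_\ell]$ are the measures $\nu_{t,c}$ and the measures $(\iota_{f_\ell})_*\lambda$, for $\lambda\in\Erg(Z)$. The space $\Erg(Z[f_\ell])$ is homeomorphic to the space obtained from $\Erg(Z)$ by attaching the cone over $C$, with its vertex at $\hat\nu$.
\end{prop}

\begin{proof}
Write $\iota=\iota_{f_\ell}$, and let $\mu$ be an ergodic measure not concentrated on $\iota(Z)$. Almost every $x=(z,a)$ has a site $\gamma$ with $\gamma z\notin U$ and $a(\gamma)\ne*$. At such a site $g(\gamma z)>0$, so $\gamma z\in F$. Therefore $\mu$ projects to $\nu$ on $Y$, and to $\hat\nu$ on $Z$.

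Let $c(x)$ be the common value of $a$ at these sites, and let $t(x)$ be the supremum of $\theta(\gamma z)$ over them. By Lemma \ref{l:type}, $x$ has type $(t(x),c(x))$. These two invariant Borel functions are almost everywhere constant, so $\mu=\nu_{t,c}$ for some $t$ and $c$.

By (T4), $\lambda(\bigcup_{n>N}U_n)\le2^{-N}$ for all $\lambda\in\M(Z)$. Thus, for each clopen $D\subseteq Z[f_\ell]$, the function $\lambda\mapsto\lambda(\iota^{-1}D)$ is a uniform limit of continuous functions. So $\iota_*$ embeds $\M(Z)$ as a compact set.

The map $(t,c)\mapsto\nu_{t,c}$ is continuous, by dominated convergence. The number $s=\hat\nu(Z_t)$ is continuous and nondecreasing in $t$, and is positive for $t=1$. If $s=0$, then $\nu_{t,c}=\iota_*\hat\nu$. If $s>0$, then $\nu_{t,c}\notin\iota_*\M(Z)$, and $\nu_{t,c}$ determines and is determined by $(s,c)$. So the $\nu_{t,c}$ form a compact cone over $C$, which meets $\iota_*\M(Z)$ only at its vertex.
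\end{proof}

\section{Orbit equivalence and subshifts}\label{s:rearr}

\subsection{A rearrangement lemma}
Let $W$ be a $\Gamma$-space factoring onto $Y$. For each $n$, let $\sigma_n$ be a homeomorphism of $V_n\subseteq W$ which preserves each pack. Define $h_n(\gamma v)=\gamma\sigma_n(v)$ for $v\in V_n$ and $\gamma\in T(v)$, and let $h_n$ be the identity outside the tiles of level $n$. This homeomorphism is locally given by elements of $\Gamma$. It preserves $U_n$ by (T3), and it preserves every $R_n$-class by (T1).

\begin{lemma}\label{l:rearr}
Let $f,f'$ be decorations of $W$ such that $f'\circ h_n=f$ on $U_n$ for all $n$. Assume that there are $\varepsilon_n\to0$ such that, for all $v\in V_n$ and $\gamma\in B_nT(v)$, the points $u=\gamma v$ and $u'=\gamma\sigma_n(v)$ satisfy the following conditions.
\begin{enumerate}
\item $d(u,u')\le\varepsilon_n$.
\item If $m<n$ and $u\in U_m$, then $f(u)=f(u')$ and $f'(u)=f'(u')$.
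\item If $m<n$ and $u\in V_m$, then $\sigma_m$ moves $u$ and $u'$ by the same element of $\Gamma$.
\end{enumerate}
Then $W[f]$ and $W[f']$ are orbit equivalent.
\end{lemma}

\begin{proof}
We use ultrametrics. A sequence of maps then converges uniformly as soon as the uniform distance between consecutive terms tends to $0$.

Let $m<n$. By (T1), the tiles of a pack of level $m$ either all lie in one tile of level $n$, or all miss the tiles of level $n$. In the first case, (T3) and (3) show that $h_n$ carries them to the tiles of a pack with the same shapes, which $\sigma_m$ permutes in the same way. Hence the $h_n$ commute. Put $H_N=h_N\cdots h_1$. By (1), both $H_N$ and $H_N^{-1}$ converge uniformly, so $H=\lim H_N$ is a homeomorphism of $W$.

Let $f^N$ be the decoration equal to $f'$ on $U_1\cup\dots\cup U_N$ and to $f$ elsewhere. We claim that, for $w\in W$ and $\gamma\in\Omega_n$,
\begin{equation}\label{e:key}
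f^n(\gamma h_nw)=f^{n-1}(\gamma w),\quad\text{and}\quad \forall m\ \ (\gamma h_nw\in U_m\Leftrightarrow\gamma w\in U_m).
\end{equation}
If $w$ is in no tile of level $n$, then $h_nw=w$ and $\gamma w\notin U_n$, so the claim is clear. Otherwise $w=\delta v$ with $v\in V_n$ and $\delta\in T(v)$. Then $\gamma w=\gamma\delta v$ and $\gamma h_nw=\gamma\delta\sigma_n(v)$ belong to the same sets $U_m$ by (T3), and to none with $m>n$. If they are in $U_m$ with $m<n$, we apply (2). If they are in $U_n$, then $\gamma h_nw=h_n(\gamma w)$, and we use $f'\circ h_n=f$. This proves \eqref{e:key}.

By Lemma \ref{l:stone}(1), the formula $\Phi_N(\iota_f(w))=\iota_{f^N}(H_Nw)$ defines a homeomorphism $\Phi_N\colon W[f]\to W[f^N]$. By (1) and \eqref{e:key}, the $\Phi_N$ converge uniformly to a continuous map $\Phi\colon W[f]\to W\times\Sigma^\Gamma$.

Fix $w$ and $\gamma$. By \eqref{e:key}, either there is $m$ such that $\gamma H_Nw\in U_m$ for all large $N$, or $\gamma H_Nw\notin\bigcup_m U_m$ for all large $N$. The sets $U_m$ are clopen, so in both cases $f^N(\gamma H_Nw)\to f'(\gamma Hw)$. Thus $\Phi\circ\iota_f=\iota_{f'}\circ H$. The same argument applies to $f'$, $f$ and the maps $h_n^{-1}$. It yields a continuous $\Psi$ with $\Psi\circ\iota_{f'}=\iota_f\circ H^{-1}$. So $\Phi$ is a homeomorphism onto $W[f']$, with inverse $\Psi$.

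It remains to compare orbits. Let $x\in W[f]$ lie above $w$, let $\gamma\in\Gamma$, and define $\delta_N$ by $H_N(\gamma w)=\delta_NH_N(w)$. Then $\Phi_N(\gamma x)=\delta_N\Phi_N(x)$. The map $H_{n-1}$ preserves each tile of level $n$. So $\delta_n=\delta_{n-1}$, unless some tile of level $n$ contains exactly one of $w$ and $\gamma w$. If this happens and $\gamma\in B_n$, then both points are in one enlarged tile. They are then $R_n$-equivalent, and no tile of higher level separates them. Thus $\delta_N$ is eventually equal to some $\delta$, and $\Phi(\gamma x)=\delta\Phi(x)$. The same holds for $\Psi$.
\end{proof}

\subsection{Passing to a subshift}
We now take $Y$ and $G$ from Proposition \ref{p:base}, and work in setting (a). The even levels, unused so far, will record the labels. Let $\omega$ be the decoration equal to $\diamond$ on $U_n\cap V_{n,1}$ for all even $n$, and to $*$ elsewhere. We call $\diamond$ a \emph{token}. Put $\hat f_\ell=(f_\ell,\omega)$. We assume that all label spaces are closed subsets of one compact metrizable zero-dimensional space, and we enumerate the clopen subsets of that space as $(\Sigma_n)_{n\text{ even}}$.

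\begin{prop}\label{p:subshift}
There is a Borel map $\ell\mapsto S_\ell$ from labellings to free minimal subshifts of $\{0,1\}^\Gamma$ such that:
\begin{enumerate}
\item $S_\ell$ is orbit equivalent to $Y[\hat f_\ell]$.
\item $\M(S_\ell)$ is affinely homeomorphic to $\M(Y[f_\ell])$.
\item $S_\ell$ is Toeplitz if $Y$ is.
\end{enumerate}
\end{prop}

\begin{proof}
Let $W=Y[f_\ell]$. We first check that the natural inclusion $Y[\hat f_\ell]\subseteq W[\omega]$ is an equality. Let $w=\lim\iota_{f_\ell}(y_j)$ lie above $y$, with $w\neq\iota_{f_\ell}(y)$. Then some fixed translate of $y_j$ is in $U_{n_j}$, with $n_j$ odd and tending to infinity. By (T2), $\omega(\gamma y_j)\to\omega(\gamma y)$ for all $\gamma$. Hence $\iota_\omega(w)\in Y[\hat f_\ell]$, as required.

By (T2) again, a point of $W[\omega]$ above $w$ differs from $\iota_\omega(w)$ by at most one additional token. The points with an additional token at the site $e$ form a wandering Borel set. So every invariant measure is concentrated on $\iota_\omega(W)$, and the projection $\M(W[\omega])\to\M(W)$ is an affine homeomorphism.

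For even $n$, define a continuous map $b_n\colon W\to\{0,1\}$ by
$$b_n(y,a)=1\iff\exists\gamma\in E_n\ \ \big(\gamma y\notin U_1\cup\dots\cup U_n\text{ and }a(\gamma)\in\Sigma_n\big).$$
Let $\sigma_n$ exchange the markers in slots $1$ and $2$ of each pack contained in $U_n$ whose first marker $w$ has $b_n(w)=1$, and fix all other markers. For odd $n$, let $\sigma_n$ be the identity. Define the decoration $\omega'$ of $W$ by $\omega'\circ h_n=\omega$ on each $U_n$.

We verify the hypotheses of Lemma \ref{l:rearr} for $\omega$ and $\omega'$. Let $v,v'$ be in a pack of even level $n$. By (T3), corresponding points of their enlarged tiles carry the same label, or are both blank. This holds in $Y$, hence in $W$ by density. Together with the bound on the mesh of $\cP_n$, it gives condition (1).

For $m<n$, the values of $\omega$, $\omega'$ on $U_m$, and the element by which $\sigma_m$ moves a marker, depend at a point $u$ on two things. One is the set $V_{Q,i}$ of level $m$ containing $u$. The other is the value of $b_m$ at the first marker of the pack of $u$, which only involves the points of $E_m^2u\subseteq B_nu$. When $u\in B_nT(v)v$, these points lie in the enlarged tile of $v$. Conditions (2) and (3) follow. Thus $W[\omega']$ is orbit equivalent to $W[\omega]=Y[\hat f_\ell]$, and in particular it is minimal.

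Write points of $W[\omega']$ as $(y,a,r)$, where $r\in\{*,\diamond\}^\Gamma$. We claim that $a$ is determined by $y$, $r$ and the set $\{\gamma\colon a(\gamma)\ne*\}$. At sites with $\gamma y\in U$, it is determined by $y$. By Lemma \ref{l:type}, all other nonblank sites carry the same label $c$. Suppose that $\gamma_0$ is such a site, and let $n$ be even. Choose $\gamma\in E_n$ with $\gamma\gamma_0y\in U_n\cap V_{n,1}$. Then $b_n(\gamma\gamma_0(y,a))=1$ if and only if $c\in\Sigma_n$. This value of $b_n$ is $1$ exactly when $r(\gamma\gamma_0)=*$. So $c$ is determined, which proves the claim.

Since every $U_n$ is contained in $G$, we have $a(\gamma)=r(\gamma)=*$ whenever $\gamma y\notin G$. For each $\gamma$ with $\gamma y\in G$, replace the letters of $y$ at $c_1\gamma$ and $c_2\gamma$ by the truth values of $a(\gamma)\ne*$ and $r(\gamma)\ne*$. This defines a continuous equivariant map $W[\omega']\to\{0,1\}^\Gamma$. It is injective by the claim and Proposition \ref{p:base}. Let $S_\ell$ be its image; then (1) and (2) hold.

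The union of all tiles is open and dense in $Y$. Above any point whose orbit stays in this union, $W[\omega']$ has a single point. So $S_\ell$ is an almost one-to-one extension of $Y$, which gives (3). Finally, fix $y_0\in Y$. Then $S_\ell$ is the orbit closure of the image of $\iota_{\omega'}\iota_{f_\ell}(y_0)$, and each letter of this configuration is a Borel function of $\ell$.
\end{proof}

\section{Reducing homeomorphism of closed sets to conjugacy and orbit equivalence}\label{s:red}

We need labellings whose multiplicities are asymptotically preserved by homeomorphisms. Let $\mu$ be the uniform measure on $2^\omega$. We let $A$ range over the nonempty closed subsets of a fixed $\mu$-null Cantor set in $2^\omega$. Let $I_A$ be the set of finite initial segments of elements of $A$. Put $C_A=2^\omega\cup I_A$, viewed as a closed subset of the compact space $2^{\le\omega}$ of finite and infinite words. Its isolated points are the elements of $I_A$, and their set of accumulation points is $A$.

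For $s\in I_A$, let $a_s$ be the leftmost point of $A$ extending $s$. For a finite word $t$, let $\hat t=t000\dots$. Define a measure on $C_A$ by
$$m_n^A=2^{n+1}\sum_{t\in2^n}\delta_{\hat t}+\sum_{s\in I_A,\ |s|\le n}\big(\delta_s-\delta_{\widehat{a_s|n}}\big),$$
where $\delta_x$ is the Dirac mass at $x$. The second sum has fewer than $2^{n+1}$ terms. So $m_n^A$ is a sum of $2^{2n+1}$ Dirac masses, and its support converges to $C_A$.

\begin{lemma}\label{l:match}
If $A$ and $A'$ are homeomorphic, there is a homeomorphism $\phi\colon C_A\to C_{A'}$ such that, for every clopen $B\subseteq C_A$, we have $m_n^A(B)=m_n^{A'}(\phi(B))$ for all large $n$.
\end{lemma}

\begin{proof}
For a clopen $B\subseteq C_A$, put
$$j(B)=\sum_{s\in I_A}\big(1_B(s)-1_B(a_s)\big).$$
This sum has finitely many nonzero terms, and $m_n^A(B)=2^{2n+1}\mu(B)+j(B)$ for large $n$. If $B$ misses $A$, then $j(B)$ is the number of isolated points of $B$. If $B$ meets $A$, it has infinitely many isolated points. Define $j'$ on $C_{A'}$ in the same way.

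Fix a homeomorphism $\psi\colon A\to A'$, and write $B\approx B'$ if
$$\psi(B\cap A)=B'\cap A',\qquad\mu(B)=\mu(B'),\qquad j(B)=j'(B').$$
We have $C_A\approx C_{A'}$, and only the empty set is related to the empty set. The three conditions are additive. By back-and-forth, it is enough to show the following: if $B\approx B'$ and $B=B_1\sqcup B_2$, then $B_1\approx B_1'$ for some clopen $B_1'\subseteq B'$.

We first find a clopen $D\subseteq B'$ with $D\cap A'=\psi(B_1\cap A)$ and $\mu(D)=\mu(B_1)$. If $\mu(B_1)=0$ take $D=\emptyset$, and if $\mu(B_2)=0$ take $D=B'$. Otherwise, the two sets $\psi(B_i\cap A)$ have disjoint clopen neighborhoods in $B'$ of arbitrarily small measure, because $A'$ is null. We enlarge the first by small cylinders, avoiding the second, until it has the dyadic measure $\mu(B_1)$.

We then correct $j'(D)$ by adding or removing isolated points. Suppose that $j'(D)<j(B_1)$. If $B_2$ meets $A$, then $B'\setminus D$ has infinitely many isolated points. If not, their number is $j(B)-j'(D)$, which is at least $j(B_1)-j'(D)$ since $j(B_2)\ge0$. In both cases we can add enough of them to $D$. The case $j'(D)>j(B_1)$ is symmetric.
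\end{proof}

We must also recognize the cone of Proposition \ref{p:erg}, although we know nothing about $\Erg(Z)$. Call a point of a space an \emph{end} if it has an open neighborhood homeomorphic to $(0,1]\times D$, with $D$ zero-dimensional, in which it lies in $\{1\}\times D$. This is a local property, and an end is never an interior point of an arc.

\begin{proof}[Proof of Theorems \ref{t:A} and \ref{t:B}]
Let $k_n=2^{2n+1}n$. For Theorem \ref{t:A} we use setting (b). For Theorem \ref{t:B} we use setting (a), with $Y$ and $G$ given by Proposition \ref{p:base}.

Let $L$ be the space of ends of $\Erg(Z)\setminus\{\hat\nu\}$. It is second countable, so there is a countable ordinal $\alpha\ge1$ such that the Cantor--Bendixson derivative $L^{(\alpha)}$ has no isolated point. Let $P$ be the compact ordinal $\omega^\alpha+1$, so that $P^{(\alpha)}$ is a single point $p$. Enumerate $P$ as $(p_i)_{i\ge1}$.

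Let $\ell^A$ be the labelling by $C_A\times P$ such that $\ell_n^A$ lists the atoms of $m_n^A\otimes\sum_{i\le n}\delta_{p_i}$ with their multiplicities, in a fixed Borel order. Put
$$X_A=Z[f_{\ell^A}],\qquad S_A=S_{\ell^A}.$$
By Lemma \ref{l:min}, $X_A$ is free and minimal. It is the orbit closure of $\iota_{f_{\ell^A}}(z_0)$ for a fixed $z_0$, so it depends on $A$ in a Borel way. The corresponding facts for $S_A$ are in Proposition \ref{p:subshift}.

Assume that $A$ and $A'$ are homeomorphic, and write $\ell=\ell^A$, $\ell'=\ell^{A'}$. Let $\phi$ be given by Lemma \ref{l:match}, and put $\bar\phi=\phi\times\mathrm{id}_P$. For any clopen partition of $C_{A'}\times P$ and all large $n$, the lists $\bar\phi\circ\ell_n$ and $\ell_n'$ have the same number of entries in each atom. So there are permutations $\pi_n\in\Sym(k_n)$ such that
$$\max_i d\big(\bar\phi(\ell_n(i)),\ell_n'(\pi_n(i))\big)\longrightarrow0 .$$
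Let $\ell''_n=\ell_n'\circ\pi_n$, and take $\pi_n$ to be the identity for even $n$. By Lemma \ref{l:stone}(1), $Z[f_\ell]$ is conjugate to $Z[f_{\ell''}]$. In setting (a), $Y[\hat f_\ell]$ is likewise conjugate to $Y[\hat f_{\ell''}]$.

In setting (b), the element $k=(\pi_n)_n$ of $K$ is an automorphism of $Z$, and $f_{\ell''}=f_{\ell'}\circ k$. So $X_A$ and $X_{A'}$ are conjugate.

In setting (a), let $\sigma_n$ permute the slots of each pack according to $\pi_n$. By (T3), Lemma \ref{l:rearr} applies to $W=Y$, $f=\hat f_{\ell''}$ and $f'=\hat f_{\ell'}$. By Proposition \ref{p:subshift}(1), $S_A$ and $S_{A'}$ are orbit equivalent.

It remains to recover $A$ from the simplex of invariant measures. By Propositions \ref{p:erg} and \ref{p:subshift}(2), the space of its extreme points is $\Erg(Z)$ with the cone over $C_A\times P$ attached at $\hat\nu$. The points of the cone outside its base are interior points of arcs. Hence the space of ends is the topological sum $L\sqcup(C_A\times P)$. Its derivative of order $\alpha$ is
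$$L^{(\alpha)}\sqcup\big((2^\omega\times P)\cup(I_A\times\{p\})\big).$$
The isolated points of this space form the set $I_A\times\{p\}$, whose set of accumulation points is $A\times\{p\}$. So the simplex determines $A$ up to homeomorphism.
\end{proof}

Recall that two free actions are \emph{continuously orbit equivalent} if a homeomorphism conjugates their topological full groups.

\begin{cor}\label{c:exact}
The following relations are Borel bireducible with $E_{S_\infty}$.
\begin{enumerate}
\item Conjugacy, and continuous orbit equivalence, of free minimal Cantor actions of any countably infinite group.
\item Flip conjugacy of minimal homeomorphisms of the Cantor space.
\item Orbit equivalence of free Toeplitz subshifts of $\{0,1\}^{\Z^d}$, for any $d\ge1$.
\end{enumerate}
\end{cor}

\begin{proof}
The lower bounds follow from Theorems \ref{t:A} and \ref{t:B} and \cite{CG}. The relations in (1) and (2) are isomorphism relations of countable structures. One uses the clopen algebra together with, respectively, the action, the topological full group, or the unordered pair formed by the homeomorphism and its inverse.

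By \cite{GMPS}, two free minimal Cantor actions of $\Z^d$ are orbit equivalent if and only if a homeomorphism maps the invariant measures of one onto those of the other. So (3) reduces to an orbit equivalence relation of the homeomorphism group of $2^\omega$, as in \cite{M}. This group is a closed subgroup of $S_\infty$.
\end{proof}

\section{A group for which orbit equivalence is not analytic}\label{s:nonan}

Embed the free group $\F_5=\langle s_1,s_2,b,r_1,r_2\rangle$ in $\SL_2(\Z)$. The subgroup $\langle s_1,s_2\rangle$ is Zariski dense. By a theorem of Bourgain and Gamburd \cite{BG}, for a large prime $p$ the Cayley graphs of the groups $\SL_2(\Z/p^n\Z)$ with respect to $s_1,s_2$ form a family of expanders. Let $\F_5$ act by left translation on $Y=\SL_2(\Z_p)$, with Haar measure $\nu$. This action is free, minimal and uniquely ergodic, and there is $\kappa_0>0$ such that, for every Borel set $B$,
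\begin{equation}\label{e:gap}
\nu(s_1B\triangle B)+\nu(s_2B\triangle B)\ge\kappa_0\min(\nu(B),1-\nu(B)).
\end{equation}

Let $\rho\colon\F_5\to\SL_2(\Z)$ send $s_1,s_2,b$ to the identity, and $r_1,r_2$ to free generators of a finite index subgroup. Put $\Delta=\Z^2$ and $\Gamma=\Delta\rtimes_\rho\F_5$. The pair $(\Gamma,\Delta)$ has relative property (T), see \cite{Bu}. We use it in the form given in \cite{J}: for each $\delta>0$, every unit vector of a unitary representation of $\Gamma$ which is sufficiently invariant under the generators is within $\delta$ of a $\Delta$-invariant vector.

Let $\Theta=\Z_p^2$, in which $\Delta$ is dense. Let $W$ be a free minimal $\F_5$-space and $m\colon W\to\Theta$ a Borel map. Define an action $\alpha(W,m)$ of $\Gamma$ on $\Theta\times W$ as follows. The group $\Delta$ translates the first coordinate, and
$$b(x,w)=(x+m(w),bw),\qquad s(x,w)=(\rho(s)x,sw)\quad\text{for }s\in\{s_1,s_2,r_1,r_2\}.$$
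This action is free. If $m$ is continuous, it is a minimal Cantor action. Its invariant (respectively, ergodic) measures are the products of Haar measure with the invariant (respectively, ergodic) measures of $W$.

\begin{lemma}\label{l:rigid}
Let $Y_1\subseteq Y$ be a Borel set of positive measure. Let $m\colon Y\setminus Y_1\to\Theta$ be Borel with countable range. For $c\in\Theta$, let $m_c$ extend $m$ by the value $c$ on $Y_1$. Then the measure-preserving actions $\alpha_c=\alpha(Y,m_c)$, for $c$ in an uncountable set, cannot all be orbit equivalent in the measured sense.
\end{lemma}

\begin{proof}
Suppose that they are. We may assume that no $c$ is a value of $m$. Choose isomorphisms $\vartheta_c$ from the orbit relations of the $\alpha_c$ to one measured equivalence relation $\mathcal R$. Put $\beta_c=\vartheta_c\alpha_c\vartheta_c^{-1}$, an action by elements of the full group of $\mathcal R$. This group is separable for the uniform metric. So we can find $c\ne c'$ such that $\beta_c$ and $\beta_{c'}$ agree on the generators of $\Gamma$ outside an arbitrarily small set. Below, \emph{small} means of measure tending to $0$ with the measure of this set.

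Let $\Gamma$ act on $L^2(\mathcal R)$ through $\beta_c\times\beta_{c'}$. The indicator function of the diagonal is almost invariant, so it is close to a real $\Delta$-invariant function. The set where this function exceeds $1/2$ is $\Delta$-invariant, and differs from the diagonal by a small set. Keep only its vertical sections which are singletons. We obtain the graph of a $\Delta$-equivariant map, defined on a $\Delta$-invariant set, which is the identity outside a small set.

Transport this map by $\vartheta_c$ and $\vartheta_{c'}$. We get a map $\psi$, defined on a $\Delta$-invariant subset of $\Theta\times Y$, which commutes with $\Delta$ and agrees with $\vartheta_{c'}^{-1}\vartheta_c$ outside a small set. Since $\Delta$ acts ergodically on $\Theta$, almost everywhere on its domain $\psi$ has the form
$$\psi(x,y)=(x+\xi(y),\bar\psi(y)).$$
We extend $\xi$ and $\bar\psi$ to Borel maps on $Y$. For each generator $s$, we have $\psi\alpha_c(s)=\alpha_{c'}(s)\psi$ outside a small set. Comparing first coordinates gives, outside a small set,
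$$\xi(s_1y)=\xi(s_2y)=\xi(y),\qquad m_c(y)+\xi(by)=\xi(y)+m_{c'}(\bar\psi(y)).$$

Let $q$ be the largest measure of a level set of $\xi$. There is a Borel union $B$ of level sets with $\min(\nu(B),1-\nu(B))\ge\min(1/3,1-q)$. By \eqref{e:gap}, $1-q$ is small. So $\xi$ is constant outside a small set, and $m_c=m_{c'}\circ\bar\psi$ outside a small set. But this equality fails everywhere on $Y_1$, because $c$ is not a value of $m_{c'}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:C}]
Apply Section \ref{s:tiles} to the group $\F_5$, in setting (a), with $G=Y$ and $k_n=n+1$. Choose in a Borel way a dense sequence $(d_i(C))_i$ in each nonempty compact $C\subseteq\Theta$. Consider the labelling $\ell_n(i)=d_i(C)$, and put $W_C=Y[f_\ell]$. Define a continuous map $m\colon W_C\to C\cup\{0\}$ by $m(y,a)=a(e)$, reading $*$ as $0$. The free minimal Cantor actions $\alpha(W_C,m)$ and $\alpha(W_C,0)$ depend on $C$ in a Borel way. Let $\mathcal A$ be the set of all $C$ for which they are orbit equivalent.

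If $C\subseteq\Delta$, the two actions have the same orbits, so $C\in\mathcal A$.

Conversely, let $C\in\mathcal A$. Since $Y$ is uniquely ergodic, Proposition \ref{p:erg} shows that every ergodic measure of $\alpha(W_C,0)$ gives an action isomorphic to $\alpha(Y,0)$. For $c\in C$, the action $\alpha(W_C,m)$, with the product of Haar measure and $\nu_{1,c}$, is isomorphic to an action $\alpha_c$ as in Lemma \ref{l:rigid}. Here $Y_1=\{\theta<g\}$, and the map on $Y\setminus Y_1$ is given by $f_\ell$. An orbit equivalence matches ergodic measures, so all the $\alpha_c$, $c\in C$, are orbit equivalent to $\alpha(Y,0)$ in the measured sense. By Lemma \ref{l:rigid}, $C$ is countable.

If orbit equivalence were analytic, $\mathcal A$ would be an analytic family of countable compact sets. By the boundedness theorem \cite[Sections 34--35]{K}, their Cantor--Bendixson ranks would be bounded by a countable ordinal. But $\Delta\subseteq\Theta$ is homeomorphic to $\Q$, so it contains compact sets of arbitrarily large countable rank. This is a contradiction. The remaining assertions follow from Theorem \ref{t:A} and the fact that orbit equivalence relations of Borel actions of Polish groups are analytic.
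\end{proof}

For a general group, our results on orbit equivalence are lower bounds only, and we do not know where the dividing line between Corollary \ref{c:exact}(3) and Theorem \ref{t:C} lies.

\begin{question}
Is orbit equivalence of free minimal Cantor actions of $\Gamma$ Borel bireducible with $E_{S_\infty}$ exactly when $\Gamma$ is amenable?
\end{question}

\end{document}
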